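\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Gd}{G^\vee}
\newcommand{\Hk}{\mathcal{H}}
\newcommand{\Zt}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}[proposition]{Corollary}

\begin{document}

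\title{Counting and Equidistribution for Reductive Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count the automorphic representations of a reductive group with almost simple derived group, ordered by the analytic conductor of an arbitrary faithful representation of the $L$-group. The count has order $Q^a(\log Q)^{b-1}$, where $a$ and $b$ are read off from the dual group, as in Malle's conjecture. Under a nondegeneracy condition we obtain an asymptotic formula with an explicit constant, equidistribution and the Sato--Tate law. The whole spectrum is counted when the automorphic quotient is compact; otherwise two local components are prescribed. We assume the local Langlands correspondence with its standard properties, so the results are unconditional for unitary, orthogonal and symplectic groups and for inner forms of $\mathrm{PGL}(n)$.
\end{abstract}

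\maketitle

\section{Introduction}

\subsection{Landscape}

Let $G$ be a connected reductive group over a number field $F$, with absolutely almost simple derived group and anisotropic center $Z$. Let ${}^LG=\Gd\rtimes\Gamma$ be its $L$-group, with $\Gamma$ a finite Galois group, and let $\g=\Lie\Gd$. Fix an algebraic representation $r:{}^LG\to\mathrm{GL}(V)$ that is faithful on $\Gd$. The local Langlands correspondence attaches to an automorphic representation $\pi$ the analytic conductor $c(\pi)$ of $L(s,\pi,r)$, in the sense of \cite{IS}. Sarnak, Shin and Templier \cite{SST} proposed to count automorphic representations by this height. The problem is posed for general $(G,r)$ in \cite{Pet} and \cite{BM}.

Lesesvre \cite{Les} solved it for the projective units of a division quaternion algebra and the standard representation. Brumley and Mili\'cevi\'c \cite{BM} treated the standard representation of $\mathrm{GL}(n)$, with a spherical condition at infinity when $n\geqslant3$. Petrow \cite{Pet} treated tori, for every $r$. These works detect the conductor by newvectors or by class field theory. Neither tool exists for a general pair $(G,r)$, and we know of no published prediction for the rate of growth in that generality. We determine this rate here.

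The definition of $c(\pi)$ already requires the local Langlands correspondence. We assume it with four of its standard properties, including the formula of Hiraga, Ichino and Ikeda for the Plancherel measure. This is Hypothesis (H) of Section \ref{sec:H}. It is a theorem for classical groups.

If $G$ is anisotropic, the universal family $\mathcal A(G)$ consists of all irreducible constituents $\pi$ of $L^2(G(F)\backslash G(\A))$. If $G$ is isotropic, we suppose given two finite places $v_1,v_2$ where $Z(F_v)$ is compact. We then keep only the $\pi$ for which $\pi_{v_1}$ is the Steinberg representation and $\pi_{v_2}$ is a fixed supercuspidal representation. Write $m(\pi)$ for the multiplicity of $\pi$. A global $L$-packet can be infinite, so we give each $\pi$ a weight $w(\pi)=\prod_v w(\pi_v)$, its share in its packet; see Section \ref{sec:weights}. For inner forms of $\mathrm{PGL}(n)$ all weights equal $1$. We study
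\[
N(Q)=\sum_{\pi\in\mathcal A(G),\ c(\pi)\leqslant Q} m(\pi)w(\pi).
\]

\subsection{Analogy with the counting of number fields}

Malle \cite{Mal} predicts the growth of the number of extensions with a given Galois group from the conjugacy classes of that group. In $\Gd$, conjugacy classes move in families. Let $x=su$ be the Jordan decomposition of $x\in\Gd$. Let $B$ be the largest central torus of the connected centralizer of $s$ that acts trivially on $V^s$. The \emph{tame stratum} $\s$ of $x$ consists of the conjugates of the elements $xb'$, where $b'\in B$ and $sb'$ has the same fixed vectors as $s$ in $\g\oplus V$. There are finitely many tame strata. Put
\[
\dim\s=\dim B,\qquad d(\s)=\tfrac12\codim\g^x,\qquad e(\s)=\codim V^x .
\]
Section \ref{sec:strata} adds \emph{wild strata}, which describe wild ramification and carry the same three invariants. Define
\begin{equation}\label{eq:a}
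a=\max_{\s\neq\{1\}}\ \frac{1+\dim\s+d(\s)}{e(\s)} .
\end{equation}
Finitely many strata attain the maximum, and we call them \emph{extremal}. The absolute Galois group of $F$ permutes them, through $\Gamma$ and the cyclotomic character. Let $b$ be the number of orbits. Applied formally to a finite group, these definitions give the exponents of Malle. The tame strata of a torus give those of \cite{Pet}.

We call $r$ \emph{balanced} if some extremal stratum is tame, is not central, and has a torus $B$ that maps onto $\Gd/\Gd_{\rm der}$. The last condition is empty when $G$ is semisimple.

\subsection{Counting law for the universal family}

\begin{theorem}[Counting law]\label{thm:count}
Assume \textup{(H)}. For all large $Q$,
\[
N(Q)\asymp Q^a(\log Q)^{b-1}.
\]
If $r$ is balanced, then $N(Q)\sim CQ^a(\log Q)^{b-1}$, with $C>0$ given by \eqref{eq:C}.
\end{theorem}

\begin{corollary}[Classical groups]\label{cor:classical}
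Theorems \ref{thm:count} and \ref{thm:equid} hold unconditionally for inner forms of $\mathrm{PGL}(n)$, unitary groups of hermitian spaces, special orthogonal groups of quadratic spaces and symplectic groups. For $\mathrm{SO}(2n)$ we require $r$ to be invariant under conjugation by $\mathrm O(2n)$. The standard representation is balanced, and it gives $N(Q)\sim CQ^a$ with the following exponents.
\[
\begin{array}{c|ccccc}
G&\mathrm{PGL}(n)&\mathrm U(n)&\mathrm{SO}(2n+1)&\mathrm{Sp}(2n)&\mathrm{SO}(2n),\ n\geqslant3\\ \hline
\dim V&n&2n&2n&2n+1&2n\\
a&n&(n+1)/2&n+1&n+1/2&n
\end{array}
\]
\end{corollary}

\noindent\textit{Remarks.} The claims in (i)--(iii) are proved in Section \ref{sec:examples}.
\begin{itemize}
\item[(i)] If $G$ is simply connected, of rank $\ell$ and with root system $\Phi$, the adjoint representation is balanced and $a=\frac12+\frac{\ell+1}{|\Phi|}$. Here $b=2$ in type $A_\ell$ with $\ell\geqslant2$, and $b=1$ otherwise. For $E_8$ the law is $CQ^{43/80}$.
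\item[(ii)] If $G$ is semisimple, every $r$ that is irreducible on $\Gd$ and of large enough dimension is balanced. We know of no case where a wild stratum is extremal.
\item[(iii)] Some condition on $r$ is needed for equidistribution. When the extremal strata are central, the twists of a single form can fill a positive proportion of the family.
\item[(iv)] For isotropic $G$, the theorem gives only a lower bound for the whole cuspidal spectrum, because of the conditions at $v_1,v_2$. Unlike \cite{Les} and \cite{BM}, we give no rate of convergence.
\end{itemize}

\subsection{Equidistribution of the universal family}

Let $\widehat G_v$ be the unitary dual of $G_v=G(F_v)$, with Plancherel measure $d\pi_v$. Put
\[
\Zt_v(s)=\int_{\widehat G_v}\frac{w(\pi_v)}{c(\pi_v)^s}\,d\pi_v,\qquad
\Zt^\star=\lim_{s\to a^+}(s-a)^b\prod_v\Zt_v(s).
\]
We will see that $\Zt_v(a)$ and $\Zt^\star$ are finite and positive. Let $\mu$ be the product of the probability measures $\mu_v=\Zt_v(a)^{-1}w(\pi_v)c(\pi_v)^{-a}d\pi_v$.

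An automorphic central character is trivial on $Z(F)$, and part of this constraint survives in the limit. Let $Z^\sharp$ be the finite group of torsion elements $z\in Z(F)$ such that $\sum_v\mu_v\{\omega_{\pi_v}(z)\neq1\}$ converges. For such $z$, the product $\prod_v\omega_{\pi_v}(z)$ is defined $\mu$-almost everywhere. Let $\Pi^\sharp$ be the set where it equals $1$ for all $z\in Z^\sharp$. The constant is
\begin{equation}\label{eq:C}
C=\frac{\vol(G(F)\backslash G(\A))}{a\,(b-1)!}\ \Zt^\star\,|Z^\sharp|\,\mu(\Pi^\sharp).
\end{equation}
When $Z=1$ this is the Plancherel volume found in \cite{Les} and anticipated in general in \cite{BM}. The last two factors resemble the Brauer group factor in Malle's conjecture \cite{LS}.

\begin{theorem}[Equidistribution]\label{thm:equid}
Assume \textup{(H)} and that $r$ is balanced. Let $S$ be a finite set of places and $X=X_S\times\prod_{v\notin S}\widehat G_v$, where $X_S\subset\widehat G_S$ is open and relatively quasi-compact, with boundary of Plancherel measure zero. Let $N(Q;X)$ be the contribution of the $\pi\in X$ to $N(Q)$. Then
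\[
\frac{N(Q;X)}{N(Q)}\longrightarrow\frac{\mu(X\cap\Pi^\sharp)}{\mu(\Pi^\sharp)}\qquad\text{as }Q\to\infty.
\]
\end{theorem}

\begin{corollary}[Sato--Tate law]\label{cor:ST}
Let $\p$ tend to infinity among the primes with Frobenius element $\sigma\in\Gamma$. Under the $\p$-component of the limit measure, $\pi_\p$ is spherical with probability tending to $1$. The law of its Satake parameter tends to the image of the Haar measure on $K^\vee\rtimes\sigma$, where $K^\vee$ is a $\Gamma$-stable maximal compact subgroup of $\Gd$.
\end{corollary}

\subsection{Organization of this article}

Section \ref{sec:ground} states the local hypothesis. Section \ref{sec:data} computes Plancherel masses on the Galois side and produces $a$ and $b$. Section \ref{sec:tf} replaces newvectors by test functions obtained from the trace Paley--Wiener theorem. Section \ref{sec:id} evaluates the central terms of the trace formula.

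These test functions are not explicit, so their orbital integrals cannot be estimated directly. We estimate them by a global argument. Section \ref{sec:spec} proves a sharp upper bound for the spectral side, valid for all test functions with nonnegative traces. The geometric side is a finite sum of Euler products. By using many primes at once, Section \ref{sec:ell} converts the spectral bound into a bound for each Euler factor, with constant $1+o(1)$. One explicit family of types, supplied by Lusztig's theory of cells, then makes the inequality strict. Section \ref{sec:ST} contains the corollaries.

\section{Groundwork}\label{sec:ground}

Fix a finite set of places $S_0$ outside which $G$ has a reductive model and $\Gamma$ is unramified. It contains the archimedean places, the places $v_1,v_2$ if they are present, and at least one other finite place. For $\p\notin S_0$ the hyperspecial subgroup $K_\p$ has volume $1$. At a finite place $v$, let $q$ be the size of the residue field. Let $W_v\supset I\supset I^+$ be the Weil, inertia and wild inertia groups, and $I^t$ the upper ramification groups. We write $\widehat f(\pi)=\operatorname{tr}\pi(f)$, $|\n|$ for the norm of an ideal, $T^\vee$ for a maximal torus of $\Gd$ and $W$ for the Weyl group. Implied constants may depend on the global data, but not on the place. Put $\Lambda(Y)=Y^a(\log 2Y)^{b-1}$.

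\subsection{The local hypothesis}\label{sec:H}

Hypothesis (H) is the following. For every finite $v$ and every Levi subgroup $M$ of $G_v$, there is a surjection $\pi\mapsto\varphi_\pi$ from irreducible representations of $M$ to relevant parameters $W_v\times\mathrm{SL}_2(\C)\to{}^LM$. Each $\pi$ carries a positive integer $n(\pi)$, the dimension of its enhancement. These integers and the sizes of the fibers are bounded in terms of $G$. Put
\[
w_0(\pi)=n(\pi)\Big/\sum_{\varphi_{\pi'}=\varphi_\pi}n(\pi')^2 ,
\]
so that $w_0\asymp1$. We require four properties.
\begin{itemize}
\item[(H1)] The correspondence is the usual one for tori. Together with $n$, it is compatible with character twists and with the Langlands classification. Tempered and square-integrable representations correspond to bounded and to bounded discrete parameters. The infinitesimal parameter is preserved on passing to a subquotient of a parabolic induction.
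\item[(H2)] If $\sigma$ is tempered, the summands of its parabolic induction have parameter $\varphi_\sigma$. Their weights $w_0$, counted with multiplicity, add up to $w_0(\sigma)$.
\item[(H3)] If $\pi'\neq\pi$ is a subquotient of the standard module of $\pi$, the monodromy operator of $\varphi_\pi$ lies in the boundary of the orbit of that of $\varphi_{\pi'}$, under the centralizer of their infinitesimal parameter.
\item[(H4)] Let $\sigma$ be square-integrable on $M$, let $\mathcal S$ be the centralizer of $\varphi_\sigma$ in $M^\vee$, and let $\mathfrak a=\Lie\mathcal S$. Along the family $\Ind(\sigma\otimes\chi)$ of unitary unramified twists, the Plancherel measure is locally
\[
c_{v,M}\,\frac{n(\sigma)}{|\pi_0(\mathcal S)|}\,\big|\gamma(0,(\g/\mathfrak a)\circ\varphi_{\sigma\otimes\chi})\big|\,d\chi .
\]
Here $d\chi$ is the Haar probability measure of the maximal compact subgroup of $\mathcal S^\circ$, and the additive character is unramified. The constant $c_{v,M}=1+O(q^{-1})$ accounts for the normalization of Haar measures.
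\end{itemize}

Property (H2) is the usual description of $R$-groups. Property (H3) is the support condition in the $p$-adic Kazhdan--Lusztig conjecture. Property (H4) is the conjecture of \cite{HII}, in the form stated in the introduction of \cite{BP2}.

For the groups of Corollary \ref{cor:classical} all of this is known. The correspondence with (H1) and (H2) is classical for inner forms of $\mathrm{GL}(n)$. For the other groups it is due to \cite{Ar2,Mok,Moe}, completed by \cite{AGIKMS,HD}. Property (H3) is \cite[Theorem E]{Sol}. For (H4) see \cite{HII,AP,ILM,BP1,BP2}. For $\mathrm{SO}(2n)$ the parameters in these references are defined up to $\mathrm O(2n)$. When $r$ is invariant this is harmless. One takes $w_0^{-1}$ to be the order of the component group modulo the center, and sums each local statement below over an $\mathrm O(2n)$-orbit.

\subsection{Weights and analytic conductor}\label{sec:weights}

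At a finite place we put $w=w_0$, with two exceptions. If $\p\notin S_0$ and $\varphi_\pi$ is unramified, $w(\pi)$ is $1$ when $\pi$ is $K_\p$-spherical and $0$ otherwise. At $v_1$ and $v_2$, $w$ is the indicator function of the prescribed representation. At an archimedean place, $w(\pi)$ is the inverse of the size of the $L$-packet. With these choices, Arthur's multiplicity formula would give total weight $1$ to a stable tempered global packet of an anisotropic group. We do not use this fact.

At a finite place, $c(\pi_v)=q^k$, where $k$ is the Artin conductor of $r\circ\varphi_{\pi_v}$. At infinity we use the conductor of \cite{IS}. It is continuous almost everywhere on the tempered dual. If $\pi_\infty$ is unitary with infinitesimal character $\lambda$, then
\[
c(\pi_\infty)\asymp c(\lambda):=\prod_{\iota:F\to\C}\ \prod_{\chi}(1+|\chi(\lambda_\iota)|),
\]
where $\chi$ runs over the weights of $V$ with multiplicity. Define $\beta(\lambda)$ by the same product over the positive roots of $\Gd$.

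\subsection{The Sauvageot density theorem}\label{sec:sauvageot}

We use the following result of \cite{Sau}, whose proof is completed in \cite{Tak}. Let $\phi$ be a bounded function on $\widehat G_S$ with relatively quasi-compact support, continuous almost everywhere on the tempered dual. For every $\varepsilon>0$ there are $h,h'\in C_c^\infty(G_S)$ with $|\phi-\widehat h|\leqslant\widehat{h'}$ on $\widehat G_S$ and $h'(1)\leqslant\varepsilon$. Suppose then that positive measures converge, against every $\widehat h$, to a measure with bounded Plancherel density. It follows that they converge against every such $\phi$.

\section{Spectral data}\label{sec:data}

\subsection{Inertial types}

An \emph{inertial type} $y$ is the conjugacy class of the restriction of a parameter to $I\times\mathrm{SL}_2$. Write $y(\pi)$ for the type of $\varphi_\pi$. Let $2d(y)$ and $e(y)$ be the Artin conductors of $\g$ and $V$. Write $y'<y$ if the restrictions to $I$ are conjugate and $d(y')<d(y)$.

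Once the restriction to $I$ is fixed, $2d(y)$ is a constant plus the dimension of a nilpotent orbit for the centralizer of inertia. So there are $O(1)$ types $y'<y$, and each has $d(y')\leqslant d(y)-1$. Moreover $y(\pi)<y(\pi')$ in (H3). Indeed, an orbit of the centralizer of inertia meets the space of monodromy operators in a union of orbits of the smaller centralizer, each of which is open in that union.

\begin{lemma}\label{lem:mass}
We have $\int_{y(\pi)=y}w_0(\pi)\,d\pi\ll q^{d(y)}$. If $G_v$ is quasi-split, the integral equals $q^{d(y)}(1+O(q^{-1/2}))$.
\end{lemma}

\begin{proof}
The possible images of Frobenius form a coset of the centralizer of $y$. This coset contains an element $n$ of finite order. Let $H$ be a maximal compact subgroup of the centralizer, normalized by $n$, and let $\mathfrak h$ be its complexified Lie algebra. The bounded parameters of type $y$ are the $H$-conjugacy classes in $Hn$. For almost every $hn$ the centralizer $\mathcal S$ of the parameter has a torus as identity component, and the parameter is discrete in the corresponding Levi subgroup.

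Since $\sum w_0(\sigma)n(\sigma)=1$ on a packet, (H4) gives the density $c_{v,M}|\pi_0(\mathcal S)|^{-1}|\gamma(0)|$ on relevant parameters. The $L$-factor at $1$, and the part of the $L$-factor at $0$ coming from nontrivial representations of $\mathrm{SL}_2$, are $1+O(q^{-1/2})$. Hence
\[
|\gamma(0)|=q^{d(y)}\,\big|\det(1-\Ad(hn)\mid\mathfrak h/\mathfrak a)\big|\,(1+O(q^{-1/2})).
\]
By the Weyl integration formula on $Hn$, the measure $|\pi_0(\mathcal S)|^{-1}|\det(1-\Ad(hn)\mid\mathfrak h/\mathfrak a)|\,d\chi$ is the image of the Haar probability measure. All parameters are relevant when $G_v$ is quasi-split.
\end{proof}

\subsection{Strata}\label{sec:strata}

Put $U=\g\oplus V$ and $\epsilon=|W|$. A torus of $\Gd$ is \emph{special} if it is conjugate to the identity component of an intersection of kernels of weights of $T^\vee$ on $U$. A \emph{flag} is a decreasing, left-continuous family $(A_t)_{t>0}$ of special tori, trivial for large $t$, with jumps in $\epsilon^{-1}\Z$. Write $A$ for its largest member, $\theta$ for its last jump, $L$ for the centralizer of $A$, and $\mathcal N$ for the normalizer of the flag. The group $\mathcal N/L$ is a subquotient of $W$. For $x=su\in\mathcal N$ put
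\begin{equation}\label{eq:m}
m=\sum_{t>0}\dim\{X\in\Lie A_t:\ \Ad(x)X=e^{2\pi it}X\}.
\end{equation}
The pair $(A_\bullet,x)$ is \emph{reduced} if every strictly smaller flag normalized by $x$ has a smaller $m$.

Let $B$ be the largest central torus of $Z_L(s)^\circ$ acting trivially on $V^{A,s}$. The \emph{stratum} $\s$ of a reduced pair consists of the conjugates of the pairs $(A_\bullet,xb')$ with $b'\in B$ and $U^{A,sb'}=U^{A,s}$. Put
\begin{equation}\label{eq:inv}
\dim\s=\dim B+m,\qquad e(\s)=\codim V^{A,x}+\int_0^\infty\codim V^{A_t}\,dt,
\end{equation}
and define $2d(\s)$ like $e(\s)$, with $\g$ in place of $V$. The tame strata are those with $A=1$; for them $\theta=0$.

Each flag carries finitely many strata. Indeed, the semisimple elements of a component of $\mathcal N$ are conjugate into a coset $T_0s_0$, where $s_0$ has finite order and centralizes the torus $T_0$. The weights of $\langle T_0,s_0\rangle$ on $U^A$ cut this coset into finitely many open subsets of cosets $sB$, and there are finitely many unipotent classes. The number of strata with $\theta\leqslant T$ is therefore polynomial in $T$.

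Each stratum contains pairs with $s$ of finite order, so $\widehat\Z^\times$ acts on strata by $s\mapsto s^k$. We let the absolute Galois group act through $\Gamma$ and the inverse of the cyclotomic character. This preserves $\dim$, $d$ and $e$, because each $\Lie A_t$ is a rational representation of $x$.

Split $\Lie A$ into eigenlines of $x$ adapted to the flag. A line with eigenvalue $e^{2\pi i\alpha}$, $0<\alpha\leqslant1$, that leaves the flag at $t_0$ contributes at most $t_0+1-\alpha$ to \eqref{eq:m}. For $\alpha<1$, the values $\alpha$ and $1-\alpha$ occur equally often. Hence
\begin{equation}\label{eq:mbound}
m\leqslant\tfrac12\dim[x,A]+\int_0^\infty\dim A_t\,dt .
\end{equation}

\begin{lemma}\label{lem:finite}
The maximum \eqref{eq:a} exists, and $ae(\s)-1-\dim\s-d(\s)\geqslant\theta-O(1)$. Every special torus $A\neq1$ satisfies
\begin{equation}\label{eq:torus}
\dim A+\tfrac12\codim\g^A-a\codim V^A\leqslant-1 .
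\end{equation}
\end{lemma}

\begin{proof}
Let $a'$ be the maximum over tame strata. The stratum of a generic element of $A$ gives \eqref{eq:torus} with $a'$ in place of $a$. Integrating along a flag and using \eqref{eq:mbound} gives the first inequality, again with $a'$. So only finitely many strata have ratio at least $a'$. Hence $a$ exists and $a\geqslant a'$.
\end{proof}

\subsection{Counting types at large primes}

Let $b_k(\p)$ be the number of extremal strata with $e(\s)=k$ that are fixed by Frobenius at $\p$.

\begin{proposition}\label{prop:good}
There is $\eta>0$ such that, for almost all $\p$,
\[
\sum_{k\geqslant1}q^{-ak}\,\Big|\sum_{e(y)=k}q^{d(y)}-b_k(\p)\,q^{ak-1}\Big|\ll q^{-1-\eta}.
\]
\end{proposition}

\begin{proof}
Let $p$ be the residue characteristic. Split $W_\p$ over $I^+$, with tame generators satisfying $\mathrm{Fr}\,\tau\,\mathrm{Fr}^{-1}=\tau^q$. A type is the class of a pair $(\psi,x)$. Here $\psi$ is the restriction to $I^+$, and $x=su$ is the product of the images of $\tau$ and of a regular unipotent element of $\mathrm{SL}_2$. Thus $s\psi s^{-1}=\psi\circ\Ad\tau$ and $u$ centralizes $\psi$. By the Jacobson--Morozov theorem, such a pair is a type if and only if some $n\in\Gd\rtimes\mathrm{Fr}$ satisfies
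\[
nxn^{-1}=x^q,\qquad n\psi n^{-1}=\psi\circ\Ad\mathrm{Fr}.
\]

Since $p$ is large, the $p$-group $\psi(I^+)$ lies in a maximal torus, and $\psi(I^t)$ lies in a unique special torus $A_t$ with the same fixed vectors in $U$. These tori are normalized by $x$ and $n$. So $W_\p$ acts on $A$ through the Galois group of a tame extension $F'$ of degree prime to $p$, which we may take of ramification index $\epsilon$. Let $\mathfrak P$ be its maximal ideal. By class field theory, $\psi$ is an equivariant homomorphism $1+\mathfrak P\to A$, and $I^{j/\epsilon}$ corresponds to $1+\mathfrak P^j$. Hence $A_\bullet$ is a flag, and $d(y)$ and $e(y)$ are given by \eqref{eq:inv}.

\emph{The wild part.} Fix $A_\bullet$, $x$ and $n$. Exactly $q^m$ equivariant homomorphisms send $1+\mathfrak P^j$ into $A_{j/\epsilon}$ for all $j$. To see this, build them by descending induction on $j$. An equivariant extension always exists, since tori are divisible and the Galois group has order prime to $p$. The choices form a torsor under $\mathrm{Hom}_{\rm Gal}(\mathfrak P^j/\mathfrak P^{j+1},A_{j/\epsilon})$. By Galois descent, this space has dimension over $\mathbf F_q$ equal to the term $t=j/\epsilon$ of \eqref{eq:m}.

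The homomorphisms whose own flag is smaller than $A_\bullet$ are counted in the same way. If $(A_\bullet,x)$ is reduced, there are $O_\theta(q^{m-1})$ of them. If it is not, the smallest flag with the same $m$ is normalized by $n$ and accounts for all $q^m$ homomorphisms. So only reduced pairs occur, and every type belongs to a stratum.

\emph{The tame part.} We use Burnside's lemma in the following form. If a bijection normalizes the action of a finite group, the number of orbits it fixes is the average number of fixed points of its translates by the group.

A stratum $\s$ contains no type unless Frobenius fixes it, so suppose it does. The classes of pairs $(A_\bullet,x)$ in $\s$ are the orbits of a finite group on an open subset of a coset $sB$. The Frobenius-fixed classes are counted by an average of the numbers of solutions of equations $\omega(s')=s'^{\,q}$ in this subset, where $\omega$ induces an automorphism of finite order of $B$. In all of $sB$ such an equation has
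\[
|\det(q-\omega\mid X_*(B))|=q^{\dim B}(1+O(q^{-1}))
\]
solutions. Those outside the open subset have a smaller torus $B$, so there are $O(q^{\dim B-1})$ of them, by induction.

Above each fixed class of $(A_\bullet,x)$, apply Burnside's lemma to the action of $Z_{\mathcal N}(x)/Z_L(x)$ on the homomorphisms $\psi$. It follows that $\s$ contains $O(q^{\dim\s})$ types, uniformly in $\s$, and more precisely $q^{\dim\s}(1+O_\theta(q^{-1}))$ types. The extremal strata give the main term. By Lemma \ref{lem:finite} and the polynomial growth of the number of strata, the other nontrivial strata contribute $O(\sum_\s q^{\dim\s+d(\s)-ae(\s)})=O(q^{-1-\eta})$.
\end{proof}

\subsection{Archimedean data and the remaining places}\label{sec:arch}

We recall some facts from \cite{Vog}. An irreducible representation $\pi$ of $G_\infty$ is the Langlands quotient of a standard module. This module is a direct summand of some $\Ind(\delta\otimes\nu)$, where $\delta$ is a discrete series of $M^1$ for a Levi subgroup $M$, and $\nu\in\mathfrak a_{M,\C}^*$. The \emph{datum} $(\delta,\nu)$ is unique up to conjugacy. If $\pi$ is unitary, then $\re\nu$ is bounded and $-\bar\nu\in W_\delta\nu$, where $W_\delta$ is the stabilizer of $\delta$. The Plancherel density is $O(\beta(\lambda))$.

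For each class of $(M,\delta)$, let $\nu_0$ run over a lattice in $i\mathfrak a_M^*$ of covering radius at most $1$, depending only on $M$. Call $\mathcal D$ the resulting set of data $j=(\delta,\nu_0)$, and $\lambda_j$ their infinitesimal characters. A ball of radius $\rho$ contains $O((1+\rho)^{O(1)})$ of the $\lambda_j$.

\begin{proposition}\label{prop:bad}
At every finite place, $\sum_yq^{d(y)-ae(y)}$ converges. So does $\sum_{j\in\mathcal D}\beta(\lambda_j)c(\lambda_j)^{-a}$.
\end{proposition}

\begin{proof}
Let $F'/F_v$ be a finite Galois extension, and extend the normalized absolute value of $F_v$ to it. Let $\mathfrak t\subset X_*(T^\vee)\otimes F'$ be an $F_v$-subspace whose bases are linearly independent over $F'$. We claim that
\begin{equation}\label{eq:integral}
\int_{\mathfrak t}\ \prod_{\alpha}\max(1,|\alpha(X)|)^{1/2}\prod_\chi\max(1,|\chi(X)|)^{-a}\,dX<\infty,
\end{equation}
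where $\alpha$ runs over the roots and $\chi$ over the weights of $V$.

Cut $\mathfrak t$ into regions where $\max(1,|\chi(X)|)\asymp2^{n_\chi}$ for every weight $\chi$ of $U$, with integers $n_\chi\geqslant0$. Let $A_t$ be the identity component of $\bigcap_{n_\chi<t}\ker\chi$. On a nonempty region, $\chi$ is trivial on $A_t$ for $t>n_\chi$ and nontrivial for $t<n_\chi-O(1)$. So the base $2$ logarithm of the integrand is
\[
\int_0^\infty\big(\tfrac12\codim\g^{A_t}-a\codim V^{A_t}\big)\,dt+O(1).
\]
Choose a basis of weights $\chi_i$ greedily, in increasing order of $n_\chi$. Then $\sum n_{\chi_i}=\int\dim A_t\,dt$. Some $\dim\mathfrak t$ of the $\chi_i$ are coordinates on $\mathfrak t\otimes F'$. So the determinant of any $\dim\mathfrak t$ points of the region is $O(2^{\sum n_{\chi_i}})$, and so is the volume of the region. By \eqref{eq:torus}, the region contributes $O(2^{-\max n_\chi})$. This proves \eqref{eq:integral}.

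At an archimedean place, the $\lambda_j$ lie within bounded distance of finitely many such subspaces, with $F'=\C$. This gives the second assertion.

Let $v$ be finite. As in Lemma \ref{lem:mass}, each type extends to a parameter $\varphi$ with $\varphi(W_v)$ finite. By Jordan's theorem, this image has an abelian subgroup $E\subset\Gd$ of bounded index. Centralizers in $\Gd$ are linear sections of $\Gd\subset\mathrm{End}(V)$, so they have boundedly many components. Hence $E\cap Z_{\Gd}(E)^\circ$ has bounded index, and it lies in a torus. Now $F_v$ has finitely many extensions of bounded degree. So for one fixed Galois extension $F'$ we may assume that $\varphi(W_{F'})\subset T^\vee$.

Through the exponential map, the restriction of $\varphi$ to a fixed small subgroup of the units of $F'$ is described by an element $X\in X_*(T^\vee)\otimes F'$, modulo a fixed lattice. Only $O(1)$ types share a given $X$. Indeed, extensions of a homomorphism across a fixed finite quotient are rigid, so their conjugacy classes are unions of components of a variety of bounded degree. Up to bounded factors, $q^{d(y)-ae(y)}$ is the integrand of \eqref{eq:integral}.

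Finally, for each $g\in\mathrm{Gal}(F'/F_v)$ there is $\omega_g\in W\rtimes\Gamma$ with $g(X)\equiv\omega_gX$ modulo the lattice. So $X$ is within bounded distance of one of the finitely many spaces $\mathfrak t=\{X: g(X)=\omega_gX\text{ for all }g\}$. By Galois descent, these spaces satisfy the assumption of \eqref{eq:integral}.
\end{proof}

\section{Trace formula}\label{sec:tf}

\subsection{The elliptic trace formula}

Put $J(f)=\sum_{\pi\in\mathcal A(G)}m(\pi)\widehat f(\pi)$. If $G$ is anisotropic, Selberg's formula reads
\begin{equation}\label{eq:TF}
J(f)=\sum_{\{\gamma\}}\vol(G_\gamma(F)\backslash G_\gamma(\A))\int_{G_\gamma(\A)\backslash G(\A)}f(g^{-1}\gamma g)\,dg,
\end{equation}
the sum being over elliptic semisimple classes in $G(F)$.

If $G$ is isotropic, every test function will have the following fixed components. At $v_1$ we take the Euler--Poincar\'e function of \cite{Ko2}, and at $v_2$ a supercuspidal matrix coefficient. Each is normalized to have trace $1$ on the prescribed representation. Then \eqref{eq:TF} is Arthur's simple trace formula \cite[\S7]{Ar1}. The trivial representation at $v_1$ does not appear, by strong approximation. We leave these two places out of the notation. The Plancherel formula for their components agrees with our definition of $w$ there.

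\subsection{Selecting the conductor}

For $\p\notin S_0$, let $\Hk_\p$ be the space of test functions supported in the union of the parahoric subgroups. For finite $v\in S_0$, let $\Hk_v$ be the space of those supported on compact elements. Call $g\in\Hk_v$ \emph{positive} if $\widehat g(\pi)\geqslant0$ for all irreducible $\pi$. The construction below is in the spirit of Dat's work on $K_0$ of a $p$-adic group \cite{Dat}.

\begin{lemma}\label{lem:select}
For each type $y$ there are positive functions $g_y,g'_y\in\Hk_v$ such that
\[
0\leqslant\widehat{g_y}-w_0\one_{y(\pi)=y}\leqslant\widehat{g'_y},\qquad g_y(1)\ll q^{d(y)},\qquad g_y'(1)\ll q^{d(y)-1}.
\]
Moreover $\widehat{g_y}(\pi)\gg1$ whenever $y(\pi)\leqslant y$.
\end{lemma}

\begin{proof}
Standard modules form a basis of the Grothendieck group. Define a linear form by giving the standard module of $\pi$ the value $w_0(\pi)\one_{y(\pi)=y}$. By (H1) and (H2), its value on $\Ind(\sigma\otimes\chi)$ does not depend on the unramified character $\chi$, first for tempered $\sigma$ and then for all $\sigma$. It is supported on finitely many Bernstein components. By the trace Paley--Wiener theorem \cite{BDK}, it is the trace of a test function $f_y$.

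The traces of each constant term $f_{y,M}$ are invariant under unramified twists, so its regular orbital integrals vanish outside $M^1$. Every regular element is elliptic in some $M$. Hence the regular orbital integrals of $f_y$ vanish on noncompact elements, and we may restrict $f_y$ to the compact ones without changing its traces. For $\p\notin S_0$, the traces are also invariant under twists by characters that factor through the Kottwitz homomorphism. So we may restrict $f_y$ to the kernel of that homomorphism. Thus $f_y\in\Hk_v$.

A representation induced from a supercuspidal one has length at most $|W|$. So the unitriangular matrix expressing standard modules in terms of irreducibles, for a given cuspidal support, has bounded size and bounded entries. The same holds for its inverse. By (H3), $\widehat{f_y}(\pi)$ is $w_0(\pi)$ if $y(\pi)=y$, is $O(1)$ if $y(\pi)<y$, and is $0$ otherwise. With a large constant $C_0$, define inductively
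\[
g_y=f_y+C_0\sum_{y'<y}g_{y'},\qquad g_y'=2C_0\sum_{y'<y}g_{y'} .
\]
The inequalities for traces follow from $w_0\gg1$. The bounds at the identity follow from the Plancherel formula and Lemma \ref{lem:mass}.
\end{proof}

Let $g_{v,k}$ and $g'_{v,k}$ be the sums of $g_y$ and $g'_y$ over $e(y)=k$. For $\p\notin S_0$ and $k=0$, take instead $g_{\p,0}=\one_{K_\p}$ and $g'_{\p,0}=0$. By Proposition \ref{prop:good},
\begin{equation}\label{eq:sandwich}
0\leqslant\widehat{g_{v,k}}-w\one_{c=q^k}\leqslant\widehat{g'_{v,k}},\qquad\sum_kg'_{\p,k}(1)\,q^{-ak}\ll q^{-2}.
\end{equation}
For a finite set $S\supset S_0$ and an ideal $\n$ prime to $S$, put $g_\n=\bigotimes_{\p\notin S}g_{\p,\operatorname{ord}_\p\n}$.

\subsection{Euler products on the geometric side}\label{sec:euler}

Write $I_\gamma$ for the connected centralizer of a semisimple element $\gamma\in G(F)$. For almost all $\p$, each root value $\alpha(\gamma)$ either equals $1$ or is not congruent to $1$. Let $\delta$ be a geometric conjugate of $\gamma$ in a parahoric subgroup at such a prime, with topological Jordan decomposition $\delta_s\delta_u$. Then $I_\delta=I_{\delta_s}$, and $\delta_u$ is central in this group. The reduction of $\delta_s$ lies in a maximal torus of the reductive quotient. Lifting this torus shows that $\delta$ lies in an unramified maximal torus. In particular $\delta$ is conjugate to $\gamma$ over the maximal unramified extension.

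Let $J'(f)$ be the part of \eqref{eq:TF} that remains after removing the torsion elements of $Z(F)$.

\begin{lemma}\label{lem:euler}
Fix $S\supset S_0$ and $h\in C_c^\infty(G_S)$. There are finitely many constants $c_i$ and families of linear forms $(\ell_{i,\p})_{\p\notin S}$ such that, for all $f=\bigotimes_{\p\notin S}f_\p$ with $f_\p\in\Hk_\p$,
\[
J'(h\otimes f)=\sum_ic_i\prod_{\p\notin S}\ell_{i,\p}(f_\p).
\]
Each family is attached to a semisimple $\gamma_i\in G(F)$ that is not a central torsion element. The form $\ell_{i,\p}$ is a combination, with coefficients of modulus $1$, of $O(1)$ orbital integrals over $I_\delta(F_\p)\backslash G_\p$ at stable conjugates $\delta$ of $\gamma_i$, for compatible measures. For almost all $\p$ we have $\ell_{i,\p}(\one_{K_\p})=1$.
\end{lemma}

\begin{proof}
Fix a faithful representation of $G$. The characteristic polynomial of a contributing element is integral outside $S$ and bounded at $S$. So finitely many geometric classes contribute. Within the geometric class of $\gamma$, a stable class is determined by its invariant in $H^1(F,G_\gamma/I_\gamma)$. By the discussion above, this invariant is unramified outside a fixed finite set. So finitely many stable classes contribute. The sum over one stable class is a finite combination of adelic $\kappa$-orbital integrals, by the pre-stabilization of the elliptic terms \cite[\S\S7, 9]{Ko1}, \cite{Lab}. These are Euler products of the stated kind.
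\end{proof}

\section{Identity contribution}\label{sec:id}

\begin{lemma}\label{lem:tauber}
Let $u$ be a multiplicative function on ideals such that
\[
\sum_\p\sum_{k\geqslant1}|u(\p^k)-b_k(\p)q^{ak-1}|\,q^{-ak}<\infty .
\]
Then
\[
\lim_{Y\to\infty}\frac1{\Lambda(Y)}\sum_{|\n|\leqslant Y}u(\n)=\frac1{a\,(b-1)!}\ \lim_{s\to a^+}(s-a)^b\sum_\n\frac{u(\n)}{|\n|^s}.
\]
\end{lemma}

\begin{proof}
Let $\s_1,\dots,\s_b$ represent the orbits of extremal strata, with fields of definition $F_i$. The Dirichlet series of $u$ is the product of $\prod_i\zeta_{F_i}(1+e(\s_i)(s-a))$ and a series that converges absolutely at $s=a$. Apply Delange's Tauberian theorem to the first factor, and dominated convergence to the convolution.
\end{proof}

By Lemma \ref{lem:mass} and Propositions \ref{prop:good} and \ref{prop:bad}, the $\Zt_v(a)$ are finite, and the lemma applies to the coefficients of $\prod_{\p\notin S_0}\Zt_\p(s)$. Hence $0<\Zt^\star<\infty$. By \eqref{eq:sandwich} it also applies to $u(\n)=g_\n(1)$.

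\begin{proposition}\label{prop:central}
Let $z\in Z(F)$ have finite order. Then $\Lambda(Y)^{-1}\sum_{|\n|\leqslant Y}g_\n(z)$ has a limit $c_S(z)$. It is zero if $z\notin Z^\sharp$. If $z\in Z^\sharp$, then as $S$ exhausts the places,
\[
c_S(z)\prod_{v\in S}\Zt_v(a)\longrightarrow\frac{\Zt^\star}{a\,(b-1)!}.
\]
\end{proposition}

\begin{proof}
We have $g_{\p,k}(z)=\int\widehat{g_{\p,k}}(\pi)\,\omega_\pi(z)^{-1}d\pi$. If $z\in Z^\sharp$, then \eqref{eq:sandwich} shows that
\[
\sum_\p\sum_kq^{-ak}\Big|g_{\p,k}(z)-\int_{c=q^k}w\,d\pi\Big|<\infty,
\]
and Lemma \ref{lem:tauber} gives the claim.

Let $z\notin Z^\sharp$. Then $\sum_\p(g_{\p,k}(1)-\re g_{\p,k}(z))q^{-ak}$ diverges for some $k$ that is the conductor of an extremal stratum. Let $b'$ be the number of extremal orbits with this conductor. Define a multiplicative function on squarefree integers by
\[
f_z(p)=p^{1-ak}\sum_{|\p|=p}g_{\p,k}(z)
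\]
for large $p$, and $f_z(p)=0$ for small $p$. Then $|f_z|\leqslant f_1$, and $f_1(p)$ is bounded with mean value $b'$. In this situation, the Wirsing--Hal\'asz theorem of \cite{IKW} states that $\sum_{n\leqslant x}f_z(n)=o(\sum_{n\leqslant x}f_1(n))$, provided that
\[
\sum_p\frac{f_1(p)-\re f_z(p)p^{-it}}p=\infty\qquad\text{for all real }t .
\]
This holds for $t=0$ by the choice of $k$. For $t\neq0$, note that $f_z(p)/f_1(p)$ lies in the convex hull of a fixed finite set of roots of unity. Moreover $f_1(p)\gg1$ on the primes that split completely in a fixed field, and $p^{it}$ stays away from these roots of unity for a subset of them with divergent reciprocal sum. Hence $\sum_{n\leqslant x}f_z(n)=o(x(\log x)^{b'-1})$.

The Dirichlet series of $g_\n(z)$ is the product of $\sum f_z(n)n^{-1-k(s-a)}$ and a second series. The latter converges absolutely at $a$ if $b'=b$. Otherwise, the absolute values of its coefficients have summatory function $O(Y^a(\log2Y)^{b-b'-1})$, by the proof of Lemma \ref{lem:tauber}. In both cases the convolution is $o(\Lambda(Y))$.
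\end{proof}

\section{Spectral error terms}\label{sec:spec}

\subsection{A uniform upper bound}

For a product $g=\bigotimes g_v$ of positive functions at finite places, put
\[
\|g\|=g(1)\prod_{\p\notin S_0,\ g_\p\neq\one_{K_\p}}(1+q^{-1/2}).
\]
Lemma \ref{lem:tauber} applies to $\|g_\n\|$ as well.

\begin{proposition}\label{prop:apriori}
Uniformly in $g$ and $\lambda$,
\[
\sum_{\dist(\lambda_\pi,\lambda)\leqslant1}m(\pi)\,\widehat g(\pi)\ll\beta(\lambda)\,\|g\| .
\]
\end{proposition}

\begin{proof}
We control the nontempered spectrum with exponential weights, an idea taken from \cite{DKV} and \cite{BM}. Use a $W$-invariant norm that is rational on the weight lattice. Let $\pi_\infty$ be unitary, with datum $(\delta_\pi,\nu_\pi)$. Its character is that of its standard module plus a combination of other standard characters. The coefficients have bounded total size, by the translation principle. The other data $(\delta,\nu)$ have the same infinitesimal character and satisfy $|\re\nu|<|\re\nu_\pi|$; see \cite{Vog}. Now $|\re\lambda_\pi|^2=|\lambda_\delta|^2+|\re\nu|^2$, and $|\lambda_\delta|^2$ is a rational number with bounded denominator. Therefore
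\begin{equation}\label{eq:gap}
|\re\nu|\leqslant|\re\nu_\pi|-c_0,\qquad c_0=c_0(G)>0 .
\end{equation}

\emph{Archimedean test functions.} Let $j=(\delta,\nu_0)\in\mathcal D$ and $R\geqslant1$. We work in a fixed strip containing all unitary parameters. Fix a Paley--Wiener function $\phi$ with $|\phi|\geqslant1$ on the part $|\im\nu|\leqslant1$ of the strip. Fix an integer $D$ divisible by every $k\leqslant\max|W_\delta|$. Let $H$ run over an $R^{-1}$-net of the unit sphere of $\mathfrak a_M$, or take $H=0$ if $\mathfrak a_M=0$. Let $E_{H,k}(\nu)$ be the $(D/k)$-th power of the $k$-th elementary symmetric function of the numbers
\[
e^{R\langle\omega\nu,H\rangle/2D}\,\phi(\omega\nu-\nu_0),\qquad\omega\in W_\delta .
\]
Then $\max_k|E_{H,k}|^{1/D}$ is comparable to the largest modulus of these numbers. Put
\[
\Psi_j(\nu)=\sum_{H,k}E_{H,k}(\nu)\overline{E_{H,k}(-\bar\nu)} .
\]
This is a $W_\delta$-invariant Paley--Wiener function of type $O(R)$. If $-\bar\nu\in W_\delta\nu$, then $\Psi_j(\nu)\geqslant0$, and $\Psi_j(\nu)\gg e^{R|\re\nu|}$ when moreover $|i\im\nu-\nu_0|\leqslant1$. On the whole strip, for any $\kappa$,
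\[
\Psi_j(\nu)\ll_\kappa R^{O(1)}e^{R|\re\nu|}\,(1+\dist(\lambda_\delta+\nu,\lambda_j))^{-2\kappa}.
\]
Assign to a standard module with datum $(\delta,\nu)$ the value $\Psi_j(\nu)$, multiplied by the proportion of the lowest $K$-types of $\Ind(\delta\otimes\nu)$ that it contains. This proportion is $\gg1$, and it is additive in direct sums. Assign $0$ to the other standard modules. By the invariant Paley--Wiener theorem \cite{CD}, these values are the traces of a function $h_j$ supported in a ball of radius $O(R)$. The Plancherel formula gives $h_j(1)\ll_R\beta(\lambda_j)$.

\emph{Removing the nontrivial classes.} The elements contributing to $J(h_j\otimes g)$ have characteristic polynomials in a finite set depending only on $R$. Outside a finite set of primes $S_1\supset S_0$, none of these is congruent to the polynomial of the identity unless it equals it. Let $\p_0\notin S_1$ have least norm subject to $g_{\p_0}=\one_{K_{\p_0}}$. Replace this component by the idempotent of the principal congruence subgroup. This can only increase $\widehat g$. The new value $g(1)$ is $O(\|g\|)$ in terms of the old function, because $|\p_0|^{\dim G}\ll\prod_{|\p|<|\p_0|}(1+q^{-1/2})$. Only the identity now contributes, so $J(h_j\otimes g)\ll_R\beta(\lambda_j)\|g\|$.

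\emph{Conclusion.} Write $\xi(\pi)=m(\pi)\widehat g(\pi)e^{R|\re\nu_\pi|}$. Say that $\pi$ is near $j$ if it has a datum $(\delta,\nu)$ with $|i\im\nu-\nu_0|\leqslant1$. By \eqref{eq:gap},
\[
\sum_{\pi\text{ near }j}\xi(\pi)\leqslant O_R(\beta(\lambda_j)\|g\|)+O_\kappa(R^{O(1)}e^{-c_0R})\sum_\pi\frac{\xi(\pi)}{(1+\dist(\lambda_\pi,\lambda_j))^{2\kappa}} .
\]
Fix $\kappa$ large in terms of $G$. Then $\Sigma=\sum_\pi\xi(\pi)(1+\dist(\lambda_\pi,\lambda))^{-\kappa}$ is finite, since the cuspidal spectrum of fixed level grows polynomially. Multiply the last display by $(1+\dist(\lambda_j,\lambda))^{-\kappa}$ and sum over $j$. Every $\pi$ is near some $j$, so
\[
\Sigma\leqslant O_R(\beta(\lambda)\|g\|)+O(R^{O(1)}e^{-c_0R})\,\Sigma .
\]
A large fixed $R$ gives the result.
\end{proof}

Let $h\in C_c^\infty(G_S)$. On the unitary dual, $|\widehat h|$ is bounded by the trace of an idempotent at the finite places of $S$, times a rapidly decreasing function of $\lambda$. Also $|g(z)|\leqslant g(1)$ for positive $g$ and central $z$. Hence, for every product $g$ of positive functions outside $S$,
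\begin{equation}\label{eq:Jbound}
J'(h\otimes g)\ll_h\|g\| .
\end{equation}

\subsection{Tails and the selection error}

Let $X$ be as in Theorem \ref{thm:equid}, or the whole space. For large $S$, define
\[
N_S(Q;X)=\sum_{\pi\in\mathcal A(G)\cap X}m(\pi)\,w(\pi_S)\sum_{|\n|\leqslant Q/c(\pi_S)}\widehat{g_\n}(\pi^S).
\]

\begin{proposition}\label{prop:tails}
We have $N(Q)\ll\Lambda(Q)$ and, uniformly in $S$,
\[
0\leqslant N_S(Q;X)-N(Q;X)\ll\Lambda(Q)\sum_{\p\notin S}q^{-2}.
\]
For fixed $S$, the terms of $N_S(Q;X)$ with $c(\pi_S)>T$ contribute at most $\varepsilon(T)\Lambda(Q)$, where $\varepsilon(T)\to0$.
\end{proposition}

\begin{proof}
At each finite $v\in S$, majorize $w\one_{c=q^k}$ by $\widehat{g_{v,k}}$. Sort $\pi_\infty$ by a nearby $j\in\mathcal D$. By Proposition \ref{prop:apriori} and Lemma \ref{lem:tauber}, the terms with given $j$ and exponents $(k_v)_{v\in S}$ contribute
\[
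\ll_S\Lambda(Q)\,\frac{\beta(\lambda_j)}{c(\lambda_j)^a}\prod_{v\in S,\ v<\infty}g_{v,k_v}(1)\,q^{-ak_v}.
\]
This is summable by Proposition \ref{prop:bad}, which proves the first and last claims. By \eqref{eq:sandwich} and telescoping, $N_S-N$ is at most a sum over $\p\notin S$ of similar expressions, with $g'$ at $\p$ and $g$ at every other finite place. The same estimate, taken with $S_0$ in place of $S$, bounds each of them by $O(q^{-2}\Lambda(Q))$.
\end{proof}

\subsection{The lower bound}\label{sec:lower}

On $G_{S_0}$, take for $h$ the product of a nonzero function of positive type at infinity and the idempotent of a compact open subgroup at the finite places. If this subgroup is small enough, only the identity contributes to $J(h\otimes f)$ for $f\in\bigotimes\Hk_\p$, by the argument with characteristic polynomials. Extend $h$ to $G_S$ by the functions $\one_{K_\p}$. By \eqref{eq:sandwich} and Lemma \ref{lem:tauber},
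\[
\liminf_{Y\to\infty}\frac1{\Lambda(Y)}\sum_{c(\pi^S)\leqslant Y}m(\pi)\widehat h(\pi_S)w(\pi^S)\geqslant\vol(G(F)\backslash G(\A))\,h(1)\,c_S(1)\Big(1-O\Big(\sum_{\p\notin S}q^{-2}\Big)\Big).
\]
Fix $S$ so that the right side is positive. By Proposition \ref{prop:apriori}, it remains positive after we discard the $\pi$ with $|\lambda_\pi|$ beyond a large bound. On the remaining terms, $c(\pi_S)$ is bounded and $\widehat h(\pi_S)\ll w(\pi_S)$. Hence $N(Q)\gg\Lambda(Q)$ for large $Q$. This proves the first assertion of Theorem \ref{thm:count}.

\section{Elliptic error terms}\label{sec:ell}

In this section $r$ is balanced. Our aim is the following estimate.

\begin{proposition}\label{prop:elliptic}
For fixed $S\supset S_0$ and $h\in C_c^\infty(G_S)$, we have $\sum_{|\n|\leqslant Y}J'(h\otimes g_\n)=o(\Lambda(Y))$.
\end{proposition}

\subsection{Bounding orbital integrals by positivity}

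Two families in Lemma \ref{lem:euler} are \emph{equivalent} if they agree on $\Hk_\p$ for almost all $\p$.

\begin{lemma}\label{lem:power}
Suppose that the families in the expansion of $J'(h\otimes f)$ are pairwise inequivalent, and that they all take the value $1$ on $\one_{K_\p}$ for every $\p\notin S$. Let $(\ell_\p)$ be one of them, with nonzero coefficient. Then
\begin{equation}\label{eq:product}
\prod_{\p\notin S}|\ell_\p(g_\p)|\ll_h\|g\|
\end{equation}
for every product $g$ of positive functions. Moreover $|\ell_\p(g_\p)|\leqslant(1+o(1))\,g_\p(1)$ as $\p\to\infty$, uniformly for positive $g_\p$.
\end{lemma}

\begin{proof}
For each other family choose a prime where it differs from $\ell_\p$, these primes being distinct. The two forms agree on $\one_{K_\p}$, so they are linearly independent. Choose a function at that prime on which $\ell_\p$ is $1$ and the other form is $0$. With these components fixed, only one Euler product survives in $J'$. Then \eqref{eq:Jbound} gives \eqref{eq:product} away from the chosen primes. A second, disjoint choice of primes gives a bound at each prime of the first choice. This proves \eqref{eq:product}.

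Suppose that $|\ell_\p(g_\p)|>(1+\varepsilon)g_\p(1)$ for some positive $g_\p$, at infinitely many primes. The product of these functions over many large primes would contradict \eqref{eq:product}.
\end{proof}

\subsection{An explicit family of types}

Fix an extremal stratum $\s$ as in the definition of a balanced representation, and put $k=e(\s)$. Its semisimple parts form an open subset $\Omega$ of a coset of $B$ in $T^\vee$, with a common connected centralizer $H^\vee$. Let $u\in H^\vee$ be the unipotent part. Let $\mathcal P$ be the set of large primes with trivial Frobenius in $\Gamma$, for which this coset contains an element of order dividing $q-1$. It has positive density, and $G_\p$ is split for $\p\in\mathcal P$.

\begin{lemma}\label{lem:types}
For $\p\in\mathcal P$ there is a positive function $t_\p\in\Hk_\p$ such that $g_{\p,k}-t_\p$ is positive and $t_\p(1)\gg q^{ak-1}$. For every family of Lemma \ref{lem:euler}, we have $\ell_\p(t_\p)=o(t_\p(1))$ as $\p\to\infty$ in $\mathcal P$.
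\end{lemma}

\begin{proof}
Let $s\in\Omega$ satisfy $s^{q-1}=1$, and let $y$ be the type defined by $su$. The element $s$ defines a character $\chi_s$ of the split torus over $\mathbf F_q$, hence of an Iwahori subgroup. By \cite{Roc}, the Hecke algebra of this character is an extension by a finite group of the Iwahori--Hecke algebra of the split group with dual $H^\vee$. This identification respects supports, involutions and parabolic induction.

We use the following results of Lusztig \cite{Lus}, with the convention that the Steinberg module belongs to the cell of the identity. Two-sided cells of the affine Weyl group correspond to unipotent classes of $H^\vee$. The cell $\mathbf c$ of $u$ has $\mathbf a$-value $\dim\mathcal B_u$, the dimension of the Springer fiber, and it meets a finite parabolic subgroup $W_J$. If a Kazhdan--Lusztig basis element from $\mathbf c$ acts nontrivially on a simple module with unipotent parameter $u'$, then either $u'$ is conjugate to $u$ or $\dim\mathcal B_{u'}>\dim\mathcal B_u$.

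\emph{Construction.} The group $W_J$ fixes a point of the apartment. Let $P$ be the parahoric subgroup of $G_\p$ at this point, and choose the Iwahori subgroup inside $P$. Take a simple module of the Hecke algebra of $W_J$ whose cell lies in $\mathbf c$, and a primitive idempotent for it. Let $t_s$ be the average of this idempotent under conjugation by $P$. Then $\vol(P)t_s$ is the character of a representation, of bounded length, of the reductive quotient of $P$. We have $0\leqslant\widehat{t_s}\leqslant|W|$. The Schur element of the module is $\asymp q^{\dim\mathcal B_u}$, so
\[
t_s(1)\asymp q^{|\Phi|/2-\dim\mathcal B_u}=q^{d(\s)},
\]
and this value does not depend on $s$.

We claim that $\widehat{t_s}(\pi)\neq0$ implies $y(\pi)\leqslant y$. The trace of $t_s$ on a standard module does not depend on the continuous parameter, so we may assume that $\pi$ is tempered. Its Hecke module is then tempered, and it has a simple summand with a parameter $u'$ as above. By \cite{KL}, the hyperbolic part of the central character of this summand is given by the neutral element of an $\mathfrak{sl}_2$-triple for $u'$. By (H1), $\varphi_\pi$ restricts to $s$ on inertia, and the same hyperbolic part is given by the neutral element of $\varphi_\pi|_{\mathrm{SL}_2}$. A neutral element determines its unipotent class. So $y(\pi)$ is the type of $su'$, which proves the claim.

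By Lemma \ref{lem:select}, $\widehat{t_s}\ll\widehat{g_y}$. There are $\asymp q^{\dim B}$ elements $s$, and each type arises from at most $|W|$ of them. So $t_\p=c_1\sum_st_s$ has the first two properties, for a small constant $c_1>0$.

\emph{Central elements.} Let $\gamma$ be central of infinite order. Then $t_s(\gamma)=\chi_s(\gamma)^{-1}t_s(1)$. Since $B$ maps onto $\Gd/\Gd_{\rm der}$, some cocharacter of $B$, viewed as a character of a maximal torus of $G$, is nontrivial on $\gamma$. It remains so modulo $\p$ for large $\p$. So the sum of $\chi_s(\gamma)$ over the whole coset vanishes. Restricting to $\Omega$ gives $t_\p(\gamma)\ll q^{-1}t_\p(1)$.

\emph{Noncentral elements.} The orbital integral of $t_s$ at a stable conjugate of $\gamma$ is a sum of terms
\[
t_s(\delta)\,\frac{\vol(P)}{\vol(I_\delta(F_\p)\cap P)},
\]
indexed with bounded multiplicity by $P$-classes of geometric conjugates $\delta\in P$ of $\gamma$. There are $O(1)$ such classes, by Section \ref{sec:euler}. Indeed, the reduction of $\delta$ lies in $O(1)$ semisimple classes, it determines $\delta_s$ up to conjugacy, and $\delta_s$ determines $\delta$ up to $|W|$ choices.

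The ratio of volumes is $O(q^{-i/2})$, where $i$ is the number of roots that belong neither to $I_\delta$ nor to the reductive quotient of $P$. If $i\geqslant1$, the term is $O(q^{-1/2}t_s(1))$. Suppose that $i=0$. In an irreducible root system, the roots outside a proper closed subsystem generate the root lattice. So the reductive quotient has the root system of $G$, and the reduction of $\delta$ is not central in it. By Gluck's theorem \cite{Glu}, the normalized character values of nonlinear irreducible representations at such elements tend to $0$ uniformly as $q\to\infty$. Linear characters contribute $O(1)$, whereas $t_s(1)\gg q$ because $\s$ is not central. The term is again $o(t_s(1))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:elliptic}]
Choose $S'\supset S$ outside which equivalent families agree and all families take the value $1$ on $\one_{K_\p}$. Write $\n=\n_1\n_2$, with $\n_1$ supported in $S'$ and $\n_2$ prime to $S'$. By \eqref{eq:Jbound}, the terms with a given $\n_1$ contribute $O(\|g_{\n_1}\|\,|\n_1|^{-a}\Lambda(Y))$, which is summable in $\n_1$. So we may fix $\n_1$, absorb $g_{\n_1}$ into $h$, and merge equivalent families. It remains to show that
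\[
\sum_{|\n|\leqslant Y}\prod_\p|\ell_\p(g_{\p,\operatorname{ord}_\p\n})|=o(\Lambda(Y))
\]
for a family $(\ell_\p)$ as in Lemma \ref{lem:power}.

For large $\p\in\mathcal P$, apply that lemma to the positive function $g_{\p,k}-t_\p$. With Lemma \ref{lem:types}, this gives
\[
|\ell_\p(g_{\p,k})|\leqslant(1+o(1))\,g_{\p,k}(1)-c_2\,q^{ak-1}
\]
for some $c_2>0$. Since $\sum_{i\geqslant1}g_{\p,i}(1)q^{-ai}\ll q^{-1}$, it follows that
\[
\sum_{i\geqslant0}|\ell_\p(g_{\p,i})|\,q^{-ai}\leqslant\Big(1-\frac{c_2}{2q}\Big)\sum_{i\geqslant0}g_{\p,i}(1)\,q^{-ai}.
\]
Let $\mathcal P_0$ be a finite set of such primes. Use \eqref{eq:product} at the primes outside $\mathcal P_0$, and apply Lemma \ref{lem:tauber}. The upper limit of our sum divided by $\Lambda(Y)$ is $O(\prod_{\p\in\mathcal P_0}(1-c_2/2q))$, uniformly in $\mathcal P_0$. This can be made arbitrarily small.
\end{proof}

\subsection{Final estimates}

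Fix $S$, and consider the positive measures on $\widehat G_S$ given by
\[
\nu_Y=\frac1{\Lambda(Y)}\sum_{\pi\in\mathcal A(G)}m(\pi)\sum_{|\n|\leqslant Y}\widehat{g_\n}(\pi^S)\,\delta_{\pi_S}.
\]
By Propositions \ref{prop:central} and \ref{prop:elliptic}, $\nu_Y(\widehat h)$ tends to $\vol(G(F)\backslash G(\A))\sum_{z\in Z^\sharp}c_S(z)h(z)$. This limit is $\nu(\widehat h)$, where
\[
d\nu=\vol(G(F)\backslash G(\A))\sum_{z\in Z^\sharp}c_S(z)\,\omega_{\pi_S}(z)^{-1}\,d\pi_S .
\]
By Section \ref{sec:sauvageot}, the convergence extends to the functions $w\one_X\one_{T<c\leqslant T'}$, for all $T,T'$ outside a countable set.

Cut the range of $c(\pi_S)$ into intervals with $T'/T$ close to $1$. The contribution of one interval to $N_S(Q;X)$ lies between the values of $\Lambda(Y)\nu_Y(w\one_X\one_{T<c\leqslant T'})$ at $Y=Q/T'$ and at $Y=Q/T$. We have $\Lambda(Q/T)\sim T^{-a}\Lambda(Q)$, and large values of $c(\pi_S)$ are negligible by Proposition \ref{prop:tails}. Therefore
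\[
\lim_{Q\to\infty}\frac{N_S(Q;X)}{\Lambda(Q)}=\vol(G(F)\backslash G(\A))\sum_{z\in Z^\sharp}c_S(z)\prod_{v\in S}\Zt_v(a)\int_X\omega_{\pi_S}(z)^{-1}\,d\mu .
\]
Now let $S$ grow. By Propositions \ref{prop:central} and \ref{prop:tails}, dominated convergence, and orthogonality of the characters of $Z^\sharp$,
\[
\lim_{Q\to\infty}\frac{N(Q;X)}{\Lambda(Q)}=\frac{\vol(G(F)\backslash G(\A))}{a\,(b-1)!}\ \Zt^\star\,|Z^\sharp|\,\mu(X\cap\Pi^\sharp).
\]
When $X$ is the whole space, this limit is $C$, and it is positive by Section \ref{sec:lower}. Theorems \ref{thm:count} and \ref{thm:equid} follow. \qed

\section{Sato--Tate corollary and examples}\label{sec:ST}

\subsection{Proof of Corollary \ref{cor:ST}}

The $\p$-component of the limit measure has a density with respect to $\mu_\p$. This density is at most $\mu(\Pi^\sharp)^{-1}$, and it is constant on the spherical dual. By Lemma \ref{lem:mass} and Proposition \ref{prop:good}, the complement of the spherical dual has $\mu_\p$-measure $O(q^{-1})$. So the $\p$-component is within $O(q^{-1})$ of the spherical Plancherel measure in total variation. The latter tends to the Sato--Tate measure \cite[\S5]{ShT}. \qed

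\subsection{Computing the exponents}\label{sec:examples}

For a stratum $\s$, call $\langle A,x\rangle$ its top layer and the nontrivial tori $A_t$ its other layers. By \eqref{eq:inv} and \eqref{eq:mbound},
\begin{equation}\label{eq:layers}
\dim\s+d(\s)\leqslant\tfrac12\big(\codim\g^{A,x}+\dim B+\dim AB\big)+\int_0^\infty\big(\tfrac12\codim\g^{A_t}+\dim A_t\big)dt .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor:classical}]
Hypothesis (H) was discussed in Section \ref{sec:H}, so it remains to find the extremal strata. Let $V_0$ be the natural representation of $\Gd$. We compute with $V_0$; for unitary groups, passing to $V=V_0\oplus V_0^*$ halves $a$.

Suppose that a layer $E$ fixes a subspace of codimension $i$ in $V_0$. Its invariants in $\mathfrak{gl}_n$, $\mathfrak{sp}_{2n}$ or $\mathfrak{so}_M$ contain $V_0^E\otimes(V_0^*)^E$, $\mathrm{Sym}^2V_0^E$ or $\wedge^2V_0^E$ respectively. They also contain $\Lie B$, or $\Lie A_t$, in direct sum with this space. The torus $AB$, or $A_t$, fixes $V_0^E$. So the term of this layer in \eqref{eq:layers} is at most
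\[
\begin{array}{c|c|c|c}
\mathrm{GL}_n&\mathrm{SL}_n&\mathrm{Sp}_{2n}&\mathrm{SO}_M\\ \hline
ni-\frac{i(i-1)}2&ni-\frac{i(i-1)+1}2&ni-\frac{i(i-2)}4&\frac{Mi}2-\frac{i^2}4
\end{array}
\]
The strata with $e=1$ are tame and consist of pseudo-reflections.

For $\mathrm{GL}_n$, semisimple pseudo-reflections give the ratio $n+1$ in \eqref{eq:a}, and transvections give $n$. When $e>1$, the table gives a ratio at most $n+1/e$. The torus of the extremal stratum maps onto $\Gd/\Gd_{\rm der}$.

In the other three cases, every layer of a stratum with $e>1$ has $i\geqslant2$. For $\mathrm{SL}_n$, transvections give $n$, and all other strata give less. For $\mathrm{Sp}_{2n}$, transvections give $n+1$, and all other strata give at most $n+1/e$. For $\mathrm{SO}_M$, each layer contributes at most $Mi/2-1$, so the ratio is at most $M/2$. Equality forces a tame stratum with $e=2$ and $\dim B=1$. This is the stratum of plane rotations, which attains it.

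In each case the extremal stratum is unique, tame and not central.
\end{proof}

We end with the remarks that follow Corollary \ref{cor:classical}.

(i) For the adjoint representation, the ratio in \eqref{eq:a} is $\frac12+(1+\dim\s)/e(\s)$. Let $h$ be the Coxeter number, so that $|\Phi|=h\ell$. By inspection, the simple factors of a proper Levi subgroup have Coxeter number at most $h\ell/(\ell+1)$, with equality only for $A_{\ell-1}\subset A_\ell$. So every torus $A'\neq1$ satisfies
\[
1+\dim A'\leqslant\frac{\ell+1}{|\Phi|}\codim\g^{A'}.
\]
Equality holds only for a maximal torus and for the center of that Levi subgroup. Apply this to $AB$ and to the $A_t$. If $AB=1$, use instead that a nontrivial conjugacy class has dimension at least $h$. The extremal strata are those of the generic elements of the tori just listed.

(ii) Put $\Delta=\frac12(\dim\g+\ell)$. The generic stratum has ratio at least $(1+\Delta)/\dim V$, and a central one has ratio $1/\dim V$. As $\dim V\to\infty$, the normalized character of $V$ tends to $0$ at each noncentral element \cite{Har}. Applying this to elements of a large fixed prime order gives $\codim V^{A'}\sim\dim V$, uniformly for tori $A'\neq1$. Each layer in \eqref{eq:layers} contributes at most $\Delta$. So a wild stratum has ratio at most $(\Delta+(1+\theta)^{-1}+o(1))/\dim V$, with $\theta\geqslant1/\epsilon$. It is not extremal when $\dim V$ is large.

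(iii) Let $G$ be the group of projective units of a division quaternion algebra, and let $V=V_0\oplus(\mathrm{Sym}^2V_0)^{\oplus3}$. The stratum $\{-1\}$ has ratio $1/2$, and all others have ratio at most $3/8$. By Theorem \ref{thm:count}, $N(Q)\asymp Q^{1/2}$. Fix $\pi\in\mathcal A(G)$ and a prime $\p\notin S_0$ where it is unramified. Twist $\pi$ by the quadratic characters that are trivial at $\p$, at $S_0$ and at the places where $\pi$ ramifies. This produces $\gg Q^{1/2}$ representations of conductor at most $Q$, all with the same component at $\p$. Since $\mu_\p$ has no atom there, the conclusion of Theorem \ref{thm:equid} fails.

\end{document}
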